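\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{The scale of chaos in temperature in the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many different Gibbs states the Sherrington--Kirkpatrick model without external field passes through as it is cooled. Every interval of low temperatures contains $N^{1/2-o(1)}$ temperatures whose Gibbs measures, built from the same disorder, have pairwise small overlaps, and it contains at most $O(N^{1/2})$ of them. In particular, the smallest change of temperature that produces chaos is $N^{-1/2+o(1)}$.
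\end{abstract}

\section{Introduction and main results.}

Fisher and Huse \cite{FH} and Bray and Moore \cite{BM} predicted that a small change of the disorder or of the temperature reorganizes a spin glass completely, and that the change needed for this decays as a power of the size of the system. For mean field models, chaos in disorder was established in \cite{Cha, Chen13}. Chaos in temperature has been harder. Chen and Panchenko \cite{CP} approached it through Ghirlanda--Guerra identities for two coupled mixed $p$-spin models with non-proportional parameters, and Panchenko \cite{Pan16} proved it for generic even mixtures under a condition on the Parisi measures. Spherical models were studied in \cite{Sub, CP17, BSZ}. For the Sherrington--Kirkpatrick (SK) model itself, Aronow and Lopatto \cite{AL1} recently proved chaos between any two distinct temperatures. In that theorem the temperatures are fixed while the number of spins $N$ grows, so it does not address the power law. Near the critical point, the replica computation of Rizzo and Crisanti \cite{RC} assigns a free energy cost of order $N|q|^7(\Delta T)^2$ to an overlap $q$ between two temperatures, which points to the scale $\Delta T\sim N^{-1/2}$. The purpose of this paper is to establish this exponent.

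For $\sigma\in\Sigma_N=\{-1,+1\}^N$ and independent standard Gaussian variables $g=(g_{ij})$, let
\[
H(\sigma)=\frac{1}{\sqrt{2N}}\sum_{i,j\le N}g_{ij}\sigma_i\sigma_j,\qquad
G_\beta(\sigma)=\frac{\exp\beta H(\sigma)}{Z(\beta)},\qquad
F_N(\beta)=\frac1N\,\e\log Z(\beta).
\]
The low temperature phase is $\beta>1$. We write $R(\sigma,\rho)=N^{-1}\sum_i\sigma_i\rho_i$ for the overlap. We denote by $\p_{\beta_1,\ldots,\beta_n}$ the joint law of $g$ and of replicas $\sigma^1,\ldots,\sigma^n$ that, given $g$, are drawn independently from $G_{\beta_1},\ldots,G_{\beta_n}$, and we set $R_{lk}=R(\sigma^l,\sigma^k)$. When all the temperatures are equal we write $\p_\beta$. Throughout, $I\subset(1,\infty)$ is a compact interval of positive length.

\smallskip
\noindent\textbf{The scale of chaos.} The first result rules out chaos at distances of order $N^{-1/2}$.

\begin{theorem}\label{ThNo}
There are $\varepsilon_0,c,C>0$ such that, for large $N$ and all $\beta,\beta'\in I$,
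\[
\p_{\beta,\beta'}\bigl(|R_{12}|\ge\varepsilon_0\bigr)\ge c\exp\bigl(-CN(\beta-\beta')^2\bigr).
\]
\end{theorem}
\noindent
Our main result shows that the Gibbs measure is renewed almost as often as this allows.

\begin{theorem}\label{ThMain}
For all $\varepsilon,\kappa>0$ there is $c>0$ with the following property. For large $N$ one can find $M\ge N^{1/2-\kappa}$ non-random points $\beta^1,\ldots,\beta^M\in I$ such that
\[
\p_{\beta^i,\beta^j}\bigl(|R_{12}|\ge\varepsilon\bigr)\le\exp(-N^c)\quad\mbox{for all }i\ne j.
\]
\end{theorem}
\noindent
Call a pair $\beta,\beta'$ \emph{$\varepsilon$-chaotic} if $\p_{\beta,\beta'}(|R_{12}|\ge\varepsilon)\le\varepsilon$. Let $M_N$ be the largest number of pairwise $\varepsilon$-chaotic points in $I$, and let $d_N$ be the infimum of $|\beta-\beta'|$ over the $\varepsilon$-chaotic pairs in $I$. The two theorems and the pigeonhole principle give the following.

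\begin{corollary}
For every $I$ and every small enough $\varepsilon>0$,
\[
N^{1/2-o(1)}\le M_N\le CN^{1/2},\qquad cN^{-1/2}\le d_N\le N^{-1/2+o(1)}.
\]
\end{corollary}
\noindent
These results identify the exponent by counting. We do not prove that \emph{every} pair with $\sqrt N|\beta-\beta'|\to\infty$ is chaotic, and we do not remove the factor $N^{o(1)}$. Both questions remain open.

\smallskip
\noindent\textbf{The approach.} At distance $N^{-1/2+\kappa}$ the predicted cost of a nonzero overlap is about $N^{2\kappa}$. This is far below the accuracy to which $\log Z$ is known, so comparing coupled free energies with the Parisi formula cannot detect it. We use such comparisons only at a much coarser scale $\delta=N^{-p}$, with $p$ small. From them we build an observable $B(g,\sigma)\in[0,1]$ with three properties:
\begin{itemize}
\item its mean moves from near $0$ to near $1$ as $\beta$ crosses a window of length $\delta$;
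\item at each temperature it fluctuates by at most about $N^{-1/2}\delta^{-2}$;
\item on two typical configurations with overlap at least $\varepsilon$ its values differ by at most $2/N$.
\end{itemize}
Temperatures at which the means of $B$ are well separated must then be chaotic.

The first candidate for $B$ is a version of the Franz--Parisi potential \cite{FP}. It has the first property by Section 3 and the second by log-concavity. In the third it has an error of a small power of $N$, which comes from a quantitative form of ultrametricity proved in Section 4. (Free energy costs for violating ultrametricity were predicted in \cite{FPV}.) The key step, in Section 5, is an averaging operation that multiplies this error by a negative power of $N$ and preserves the other two properties. We apply it a bounded number of times. The proof relies on three recent preprints \cite{Lop, AL1, AL2}, through statements (A)--(C) below.

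\section{Preliminary results.}

The constants $c,C>0$ do not depend on $N$, and $N$ is always large. Let $\mu=\mu_\beta$ be the Parisi measure, which is unique \cite{AC2}, and let $\zeta(t)=\zeta_\beta(t)=\mu([0,t])$. If
\[
\Phi_t+\tfrac12\bigl(\Phi_{xx}+\zeta\Phi_x^2\bigr)=0,\qquad\Phi(1,x)=\log2\cosh\beta x,
\]
then $F_N(\beta)$ converges to $\PP(\beta)=\Phi(0,0)-\frac{\beta^2}{2}\int_0^1t\zeta(t)\,dt$ \cite{Tal06}. The spatial derivatives of $\Phi$ of positive order are bounded and depend continuously on $(\beta,\mu)$ \cite{AC1}. Put $u=\Phi_x/\beta$, let $dX_t=\beta\zeta u(t,X_t)\,dt+dW_t$ with $X_0=0$, and set
\[
V_t=u_x(t,X_t),\qquad\Gamma(t)=\e\,u(t,X_t)^2,\qquad\chi(t)=\beta\int_t^1\zeta(s)\,ds.
\]
By It\^o's formula,
\begin{equation}\label{ito}
du(t,X_t)=V_t\,dW_t,\qquad dV_t=-\beta\zeta V_t^2\,dt+u_{xx}\,dW_t.
\end{equation}
We quote the following results, valid for each $\beta>1$.

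\begin{enumerate}
\item[(A)] (Lopatto \cite{Lop}.) The support of $\mu$ is an interval $[0,q_\beta]$ with $0<q_\beta<1$. The measure has a smooth density on $[0,q_\beta)$ and an atom at $q_\beta$. We have $\Gamma(t)=t$ on $[0,q_\beta]$ and
\begin{equation}\label{zeta}
\zeta(t)=\frac{\e\,u_{xx}(t,X_t)^2}{2\beta\,\e V_t^3},\qquad0\le t<q_\beta.
\end{equation}
On an interval where $\zeta$ is a positive constant, $\Gamma'$ is first strictly decreasing and then strictly increasing, where either part may be empty.

\item[(B)] (Aronow and Lopatto \cite[Theorem 1.2]{AL1}.) Under $\p_\beta$ the array $(R_{lk})_{l<k}$ converges in law to $(\epsilon_l\epsilon_kU_{lk})_{l<k}$. Here $U$ is the overlap array of the Ruelle cascade with $U_{12}\sim\mu$, and the $\epsilon_l$ are independent fair signs.

\item[(C)] (Aronow and Lopatto \cite{AL2}.) $|F_N(\beta)-\PP(\beta)|\le C_\beta N^{-2/3}$. Any fixed power of $N$ would do, after adjusting exponents below.
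\end{enumerate}
The set of $\beta$ for which (C) holds for all $N$ with a given constant is closed. By Baire's theorem, $I$ has a subinterval on which one constant works. Except in the proof of Theorem \ref{ThNo}, we replace $I$ by such a subinterval.

\begin{lemma}\label{LemScalar}
Let $\beta\in I$.
\begin{enumerate}
\item[(a)] $V_0=1$, $\e V_t=\chi(t)$ on $[0,q_\beta]$, and $q_\beta\ge1-1/\beta$.
\item[(b)] $u_{xx}(t,x)<0$ for $x>0$, and $\log u_x(t,x)=-2\beta|x|+O(1)$.
\item[(c)] There is $t_*\in(0,\inf_Iq_\beta)$ such that $\zeta_\beta(t)$ and its $t$-derivatives are continuous on $I\times[0,t_*]$, and $\zeta_\beta'\ge c$ there. Also $\zeta_\beta(0)=0$.
\item[(d)] $\Gamma(t)<t$ on $(q_\beta,1]$.
\end{enumerate}
\end{lemma}
\pf On $[0,q_\beta]$ we have $\e V_t^2=\Gamma'(t)=1$. Hence $V_0=1$ and, by (\ref{ito}), $d\,\e V_t=-\beta\zeta\,dt$. For $t\ge q_\beta$ we have $u=\tanh\beta x$, so $\e V_{q_\beta}=\beta(1-q_\beta)=\chi(q_\beta)$. This gives $\e V_t=\chi(t)$ and $1=\chi(0)\ge\beta(1-q_\beta)$, which is (a).

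The function $u_x$ is given by the Feynman--Kac formula for $X$, with the bounded potential $\beta\zeta u_x$ and terminal value $\beta\cosh^{-2}\beta x$. The drift is bounded, so the estimate in (b) follows. The function $u_{xx}$ is odd. For $x>0$ it is given by the Feynman--Kac formula for $X$ killed at $0$, with potential $3\beta\zeta u_x$ and a negative terminal value, so it is negative. Started at a small $x>0$, the process survives and ends in $[1,2]$ with probability at least $cx$. Thus $u_{xxx}(0,0)<0$, and (\ref{zeta}) gives $\zeta(0)=0$ and $\zeta'(0)=u_{xxx}(0,0)^2/2\beta>0$.

Consider the expectation along $X$ of a polynomial in $u_x,u_{xx},\ldots$. By It\^o's formula, its $t$-derivative is an expectation of the same kind with coefficients affine in $\beta\zeta$. Since $\e V_t^3\ge1$, differentiating (\ref{zeta}) expresses all derivatives of $\zeta$ through such expectations. They are continuous in $(\beta,t)$, because uniqueness makes $\mu_\beta$ weakly continuous. This proves (c).

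Finally, $\Gamma'(q_\beta)=1$. By the last part of (A), $\Gamma(t)-t$ first strictly decreases and then strictly increases on $[q_\beta,1]$. It starts at $0$ and $\Gamma(1)<1$, so (d) holds.
\eop

Signed permutations of the coordinates act on $g$ and on the replicas and preserve $H$. We call a function of $(g,\sigma^1,\ldots,\sigma^n)$ \emph{invariant} if this action leaves it unchanged. The next lemma is a direct application of the standard theory of log-concave measures.

\begin{lemma}\label{LemConc}
(a) Let $f(g,\sigma^1,\ldots,\sigma^n)$ be $L$-Lipschitz in $g$, and let $\bar f$ be its conditional mean under $\p_{\beta_1,\ldots,\beta_n}$ given the replicas. Then $\e\exp t(f-\bar f)\le\exp(t^2L^2/2)$ for all $t$. If $f$ is invariant, then $\bar f$ is constant when $n=1$ and is a function of $R_{12}$ when $n=2$.

(b) For every event $\mathcal A$ and $n\le3$,
\[
\p_{\beta_1',\ldots,\beta_n'}(\mathcal A)\le\exp\Bigl(CN\sum_l(\beta_l'-\beta_l)^2\Bigr)\,\p_{\beta_1,\ldots,\beta_n}(\mathcal A)^{1/2}.
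\]
\end{lemma}
\pf Given the replicas, $g$ has density proportional to
\[
\exp\Bigl(-\frac{|g|^2}{2}+\sum_l\beta_lH(\sigma^l)-\sum_l\log Z(\beta_l)\Bigr).
\]
Here $H$ is linear and $\log Z$ is convex in $g$. By the Bakry--\'Emery criterion \cite{BGL}, this law satisfies the Gaussian Poincar\'e and concentration inequalities. The group acts transitively on $\Sigma_N$ and on the pairs with a given overlap, so (a) follows.

By Jensen's inequality, the density of the first law in (b) with respect to the second is at most $\prod_l\exp\bigl[(\beta_l'-\beta_l)(H(\sigma^l)-\langle H\rangle_{\beta_l})\bigr]$, where $\langle\cdot\rangle_\beta$ is the Gibbs average. The function $H$ is invariant and $\sqrt N$-Lipschitz. By (a) and the inequalities of H\"older and Jensen, the second moment of the density is at most $\exp\bigl(CN\sum_l(\beta_l'-\beta_l)^2\bigr)$. Now apply the Cauchy--Schwarz inequality.
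\eop

\noindent\textbf{The Guerra--Talagrand bound.} Let $Q(s)$, $0\le s\le T$, be a Lipschitz path of symmetric $n\times n$ matrices with $Q(0)=0$ and $Q'$ positive semidefinite, ending at a matrix $Q^*$ with unit diagonal. Let $m(s)\in[0,1]$ be nondecreasing and let $\lambda_{lk}\in\mathbb R$. Solve
\[
\mathcal L\Psi:=\Psi_s+\frac12\sum_{l,k}Q'_{lk}\bigl(\partial_l\partial_k\Psi+m\,\partial_l\Psi\,\partial_k\Psi\bigr)=0
\]
with $\Psi(T,x)=\log\sum_{\epsilon\in\{\pm1\}^n}\exp\bigl(\sum_l\beta_l\epsilon_lx_l+\sum_{l<k}\lambda_{lk}\epsilon_l\epsilon_k\bigr)$. Guerra's interpolation for several replicas (\cite[Section 15.7]{Tal11}, \cite{Pan18}) gives
\begin{equation}\label{GT}
\frac1N\,\e\log\!\!\sum_{(R_{lk})=Q^*}\!\!e^{\sum_l\beta_lH(\sigma^l)}\le\GG:=\Psi(0,0)-\sum_{l<k}\lambda_{lk}Q^*_{lk}-\frac12\int_0^T\!m\sum_{l,k}\beta_l\beta_kQ_{lk}Q'_{lk}\,ds.
\end{equation}
We describe a path by listing its increments, which are always performed in increasing order of $m$. An increment \emph{in direction $\gamma$} has $Q'=\gamma\gamma^{\top}$. Unless stated otherwise, $\lambda=0$.

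The \emph{optimal diffusion} $Z$ starts at $0$ and has covariance $Q'$ and drift $mQ'\nabla\Psi$. Along it, $\nabla\Psi$ is a martingale. If $\widetilde\Psi$ has the same terminal value as $\Psi$, It\^o's formula and completing a square give
\begin{equation}\label{comp}
\Psi(0,0)=\widetilde\Psi(0,0)+\e\int_0^T\Bigl(\mathcal L\widetilde\Psi-\frac m2\,\nabla(\Psi-\widetilde\Psi)^\top Q'\,\nabla(\Psi-\widetilde\Psi)\Bigr)(s,Z_s)\,ds.
\end{equation}
Suppose the multipliers enter through a term $\lambda\phi(\epsilon)$. Then $\partial_\lambda\Psi(0,0)$ is the mean of $\phi$ under the single-site Gibbs measure at $Z_T$. Since $m\le1$, we also have $\partial^2_\lambda\Psi(0,0)\le\|\phi\|_\infty^2$. Therefore
\begin{equation}\label{lambda}
\inf_\lambda\GG\le\GG|_{\lambda=0}-\frac{(\partial_\lambda\GG|_{\lambda=0})^2}{2\|\phi\|_\infty^2}.
\end{equation}
Combining (\ref{GT}), (C) and Gaussian concentration of the free energies gives the following.

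\begin{lemma}\label{LemProb}
Let $n\le3$ and $\beta_l\in I$. Suppose that $Q^*$ admits a bound $\GG\le\sum_l\PP(\beta_l)-\Delta$ with $N^{-1/4}\le\Delta\le1$. Then, with probability at least $1-e^{-cN\Delta^2}$, the product of the Gibbs measures gives mass at most $e^{-N\Delta/2}$ to $\{(R_{lk})=Q^*\}$.
\end{lemma}

\section{The cost of changing the temperature.}

\begin{proposition}\label{PropTemp}
Let $0<S_-<S_+\le t_*/2$. There are $\beta_0\in I$ and $c,\delta_0>0$ such that $\beta_0+\delta_0\in I$ and the following holds. For $0<\delta\le\delta_0$ and $S\in[S_-,S_+]$, the constraint $Q^*_{12}=S$ at inverse temperatures $\beta_0,\beta_0+\delta$ admits a bound
\[
\GG\le\PP(\beta_0)+\PP(\beta_0+\delta)-c\delta^2.
\]
\end{proposition}

Let $\beta_1,\beta_2\in I$ be close, and mark the objects of Section 2 at $\beta_l$ by the index $l$. The two replicas will share one Brownian motion, but each will run on its own clock. Given a small $\theta\in C^1[0,S]$, define
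\[
\gamma=(e^{-\theta/2},e^{\theta/2}),\quad t_l(s)=\int_0^s\gamma_l^2,\quad b_l=\beta_l\gamma_l,\quad z_l(s)=\zeta_l(t_l(s)),
\]
\[
m=\frac{z_1b_1^2\gamma_1^2+z_2b_2^2\gamma_2^2}{(b\cdot\gamma)^2},\qquad D(s)=\int_s^S\bigl(\operatorname{diag}(z_1b_1^2,z_2b_2^2)-m\,bb^\top\bigr).
\]
The function $m$ is chosen so that $\gamma^\top D'\gamma=0$.

\begin{lemma}\label{LemPath}
If $|\beta_1-\beta_2|$ is small enough, uniformly in $S\in[S_-,S_+]$, one can choose $\theta$ so that $D\gamma=0$ on $[0,S]$. Moreover $\|\theta\|_{C^1}\to0$ uniformly as $\beta_1-\beta_2\to0$.
\end{lemma}
\pf It suffices to solve
\[
\mathcal E(\theta):=\frac{e^{-\theta}D_{11}-e^\theta D_{22}}{S-s}=0.
\]
Indeed, this equation says that $\gamma_1(D\gamma)_1=\gamma_2(D\gamma)_2$. It also gives $(\gamma^\top D\gamma)'=\theta'(e^\theta D_{22}-e^{-\theta}D_{11})=0$, so the sum of these two equal quantities vanishes, as it does at $s=S$.

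By Lemma \ref{LemScalar}(c), $\mathcal E$ is a continuously differentiable map from a neighborhood of $0$ in $C^1[0,S]$ to $C^1[0,S]$. After rescaling $[0,S]$ to $[0,1]$, the map and its derivative are continuous in $(\beta_1,\beta_2,S)$. If $\beta_1=\beta_2=\beta$, then $\theta=0$ is a solution, with $m=\zeta/2$. Put $A(s)=\int_s^S\zeta$ and $k(s)=\int_0^s\theta$. The derivative of $\mathcal E$ at this solution is $-\beta^2A/(S-s)$ times the operator
\[
\theta\mapsto\theta+\frac1A\int_s^S\zeta\theta+\frac2A\int_s^S\zeta'k.
\]
The function $A/(S-s)$ is smooth and positive. The sum of the first two terms has the bounded inverse $f\mapsto f-A^{-2}\int_s^SA\zeta f$, and the third term is compact. If $\theta$ is in the kernel, multiplying by $A$ and differentiating gives $A\theta'=2\zeta\theta+2\zeta'k$. Then $y=Ak$ satisfies $y''=(\zeta'/A)y$ and $y(0)=y(S)=0$. Since $\zeta'\ge0$, the maximum principle gives $y=0$. The derivative is therefore invertible, and the lemma follows from the implicit function theorem and compactness of the set of parameters.
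\eop

For this $\theta$, the function $m$ is close to $\zeta_1/2$ in $C^1$. So it is increasing, and $m(S)<\min_lz_l(S)$. On $[0,S]$ we use the increments in direction $\gamma(s)$ with parameter $m(s)$. After that, replica $l$ receives its own increments for $t\in[t_l(S),1]$, with parameter $\zeta_l(t)$. Since $\gamma_1\gamma_2=1$, the path ends at $Q^*_{12}=S$. Let
\[
\Delta=\PP(\beta_1)+\PP(\beta_2)-\GG.
\]
Let $W$ be the Brownian motion that drives the optimal diffusion on $[0,S]$. We realize the scalar diffusions $X^1,X^2$ on the same space, driving $X^l_{t_l(s)}$ by $\int_0^s\gamma_l\,dW$.

\begin{lemma}\label{LemDef}
We have $\displaystyle\int_0^{S/2}\e\bigl(V^1_{t_1(s)}-V^2_{t_2(s)}\bigr)^2ds\le C\Delta$.
\end{lemma}
\pf We compare with the control representation of each scalar functional, in the spirit of \cite{AC2, Mou}. Below, $\Phi_l,u_l,X^l,V^l$ are evaluated at time $t_l(s)$. We have $\Psi(S,x)=\Phi_1(x_1)+\Phi_2(x_2)$. The processes $\alpha^l_s=\partial_l\Psi(s,Z_s)/\beta_l$ are martingales with $\alpha^l_0=0$ and $\alpha^l_S=u_l(Z^l_S)$. Write $d\alpha^l=A^l\gamma_l\,dW$. Define $Y^l$, started at $0$, by the second of the equations
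\[
dZ^l=\gamma_l\,dW+m\gamma_l\,(b\cdot\alpha)\,ds,\qquad dY^l=\gamma_l\,dW+\beta_lz_l\gamma_l^2\alpha^l\,ds.
\]
It\^o's formula gives
\begin{align*}
\Psi(0,0)&=\sum_l\e\Phi_l(Z^l_S)-\frac12\int_0^Sm\,\e(b\cdot\alpha)^2,\\
\e\Phi_l(Y^l_S)&=\Phi_l(0,0)+\frac12\int_0^Sz_lb_l^2\,\e\bigl[(\alpha^l)^2-(\alpha^l-u_l(Y^l))^2\bigr].
\end{align*}
Since $\Phi_l$ is convex with bounded second derivative,
\[
\Phi_l(Z^l_S)\le\Phi_l(Y^l_S)+\beta_l\alpha^l_S(Z^l_S-Y^l_S)-c\bigl(\alpha^l_S-u_l(Y^l_S)\bigr)^2.
\]
By the martingale property, the middle term has mean $\int_0^S\e[mb_l\alpha^l(b\cdot\alpha)-z_lb_l^2(\alpha^l)^2]$. Put $\Lambda=\e\,\alpha\alpha^\top$ and
\[
\mathcal D=\sum_l\Bigl(\frac12\int_0^Sz_lb_l^2\,\e\bigl(\alpha^l-u_l(Y^l)\bigr)^2+c\,\e\bigl(\alpha^l_S-u_l(Y^l_S)\bigr)^2\Bigr).
\]
Combining these relations, we get $\Psi(0,0)\le\sum_l\Phi_l(0,0)+\frac12\int_0^S\tr(D'\Lambda)-\mathcal D$. The last term of (\ref{GT}), without its minus sign, equals $\sum_l\frac{\beta_l^2}2\int_0^1t\zeta_l\,dt+\frac12\int_0^S\tr(D'Q)$. Integrating by parts, with $D(S)=0$ and $\Lambda(0)=Q(0)=0$, we obtain
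\[
\Delta\ge\mathcal D+\frac12\int_0^S\tr\bigl(D(\Lambda'-Q')\bigr).
\]
Because $D\gamma=0$, we have $\tr(DQ')=0$ and $D=\nu\,nn^\top$, where $n=(\gamma_2,-\gamma_1)$ and $\nu=-D_{12}=\beta_1\beta_2\int_s^Sm$. Thus
\begin{equation}\label{gain}
\Delta\ge\mathcal D+\frac12\int_0^S\nu\,\e(A^1-A^2)^2.
\end{equation}
The derivative of $Y^l-X^l$ is $\beta_lz_l\gamma_l^2(\alpha^l-u_l(X^l))$. Gronwall's inequality gives $\e(Y^l_S-X^l_S)^2\le C\mathcal D$, and hence $\e(\alpha^l_S-u_l(X^l_S))^2\le C\mathcal D$. By (\ref{ito}) and It\^o's isometry, $\int_0^S\e(A^l-V^l)^2\le C\mathcal D$. Since $\nu\ge c$ on $[0,S/2]$, the lemma follows from (\ref{gain}).
\eop

\noindent\textbf{Proof of Proposition \ref{PropTemp}.} We remove the dependence on the clocks by using $\chi$ as time. We have $1-\chi_\beta(t)\asymp t^2$ on $[0,t_*]$, uniformly on $I$. So there are $t'>0$ and a nondegenerate compact interval $\mathcal J$ contained in $\chi_\beta([t',S_-/4])$ for every $\beta\in I$. For a smooth function $\psi$, define $\psi_\beta$ by $\psi_\beta(\chi_\beta(t))=\e\psi(V_t)$. By (\ref{ito}), at $y=\chi_\beta(t)$ with $0<t\le t_*$,
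\begin{equation}\label{FPeq}
\psi_\beta'(y)=\e V_t^2\psi'(V_t)-\frac{\e\,\psi''(V_t)u_{xx}(t,X_t)^2}{2\beta\zeta(t)}.
\end{equation}
For a continuous function $w$ on $\mathcal J$, let $\Theta(\beta)=\int_{\mathcal J}w\psi_\beta$. This is continuous in $\beta$.

Suppose that $y=\chi_1(t_1(s))\in\mathcal J$. Then $s\le S/2$ and $t_2(s)\in[t'/2,S_-/2]$. By Lemma \ref{LemScalar}(a), $|y-\chi_2(t_2(s))|\le\e|V^1_{t_1(s)}-V^2_{t_2(s)}|$, and by (\ref{FPeq}), $\psi_{\beta_2}$ is Lipschitz on $\chi_2([t'/2,S_-/2])$. Hence
\[
|\psi_{\beta_1}(y)-\psi_{\beta_2}(y)|\le C\,\e\bigl|V^1_{t_1(s)}-V^2_{t_2(s)}\bigr|.
\]
Integrating in $y$ and using Lemma \ref{LemDef}, we find
\begin{equation}\label{Theta}
\bigl(\Theta(\beta_1)-\Theta(\beta_2)\bigr)^2\le C\Delta.
\end{equation}

We claim that the functions $\psi_\beta$ on $\mathcal J$, for all $\psi$, determine $\beta$. Fix $y=\chi_\beta(t)$ in the interior of $\mathcal J$. The values $\psi_\beta(y)$ determine the law of $V_t$, and thus the top $v_*=u_x(t,0)$ of its support. The function $u_x(t,\cdot)$ is even and strictly decreasing on $x>0$, so $u_{xx}^2=\beta\zeta(t)\,\Xi(u_x)$ for a continuous positive function $\Xi$ on $(0,v_*)$. Since $X_t$ has a positive density, (\ref{FPeq}) determines $\Xi$. Now
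\[
1=\int_0^\infty u_x\,dx=\int_0^{v_*}\frac{v\,dv}{\sqrt{\beta\zeta(t)\Xi(v)}},\qquad x=\int_{u_x(t,x)}^{v_*}\frac{dv}{\sqrt{\beta\zeta(t)\Xi(v)}}\quad(x>0).
\]
The first identity determines $\beta\zeta(t)$, and the second then determines $u_x(t,\cdot)$. By Lemma \ref{LemScalar}(b), its rate of decay is $2\beta$. This proves the claim.

Write $I=[\beta_-,\beta_+]$. By the claim we can fix $\psi$ and $w$ with $\Theta(\beta_+)-\Theta(\beta_-)=2c_1|I|>0$. Let $\beta_0$ minimize $\Theta(\beta)-c_1\beta$ on $I$. Then $\beta_0<\beta_+$ and $\Theta(\beta_0+\delta)-\Theta(\beta_0)\ge c_1\delta$. Now (\ref{Theta}) finishes the proof.
\eop

\section{Ultrametricity at small overlaps.}

In this section all replicas have the same $\beta\in I$. We show that a configuration far from two correlated configurations has nearly the same overlap with both.

\begin{proposition}\label{PropUltra}
Let $0<a_-<a_+\le t_*/2$. There is $r_0>0$, depending only on $I$ and $[a_-,a_+]$, such that for each $\beta\in I$ and $N^{-1/10}\le\eta\le1$,
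\[
\p_\beta\Bigl(|R_{12}|\in[a_-,a_+],\ \min(|R_{13}|,|R_{23}|)\le r_0,\ \bigl||R_{13}|-|R_{23}|\bigr|>\eta\Bigr)\le e^{-cN\eta^4}.
\]
\end{proposition}
\noindent
Here and in the next lemma, $c$ and the meaning of ``large $N$'' may depend on $\beta$, but the overlap thresholds do not. We first exclude gross violations.

\begin{lemma}\label{LemHub}
For each $\varepsilon>0$ there is $h(\varepsilon)>0$, depending only on $\varepsilon$ and $I$, such that for each $\beta\in I$,
\[
\p_\beta\bigl(|R_{12}|\ge\varepsilon,\ |R_{23}|\ge\varepsilon,\ |R_{13}|\le h(\varepsilon)\bigr)\le e^{-cN}.
\]
\end{lemma}
\pf We may assume that $\varepsilon\le t_*$. First, for every $x>0$,
\begin{equation}\label{top}
\p_\beta(|R_{12}|\ge q_\beta+x)\le e^{-cN}.
\end{equation}
For the constraint $Q^*_{12}=a$, use common increments on $[0,a]$ with parameter $\zeta/2$, followed by independent increments on $[a,1]$ with parameter $\zeta$. At $\lambda=0$ we get $\GG=2\PP(\beta)$ and $\partial_\lambda\GG=\Gamma(a)-a$. So (\ref{top}) follows from (\ref{lambda}), Lemma \ref{LemScalar}(d), Lemma \ref{LemProb} and the symmetry $\sigma\to-\sigma$.

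Let $J=(g+g^\top)/\sqrt{2N}$, so that $H(\sigma)=\sigma^\top J\sigma/2$. For a bounded Lipschitz function $\varphi$, put $K(\sigma,\rho)=N^{-1}\sigma^\top\varphi(J)\rho$. This is invariant and $CN^{-1/2}$-Lipschitz in $g$. By Lemma \ref{LemConc}, outside an event of exponentially small probability, $K(\sigma^1,\sigma^1)$ is within any fixed error of its mean, and $K(\sigma^1,\sigma^2)$ is within any fixed error of its conditional mean $k_N(R_{12})$.

The function $k_N$ is odd, and
\begin{equation}\label{holder}
|k_N(q)-k_N(q')|\le C|q-q'|^{1/2},
\end{equation}
with $C$ depending only on $\varphi$ and $I$. Indeed, changing $xN$ coordinates of $\sigma^2$ changes $K$ by at most $C\sqrt x$. It also tilts the conditional law of $g$ by the exponential of a linear function with gradient of norm at most $C\sqrt{xN}$. Along this tilt, the Poincar\'e inequality bounds the derivative of the mean of $K$ by $C\sqrt x$.

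Let $T_n$ be the monic Chebyshev polynomials of the second kind: $T_{-1}=0$, $T_0=1$ and $T_{n+1}=xT_n-T_{n-1}$. We modify them to be constant on either side of $[-3,3]$, which has a negligible effect. Take $\varphi=T_n$. Along a subsequence, let $f_n$ be the uniform limit of $k_N$, and let $\bar f_n$ be the limit of the mean of $K(\sigma^1,\sigma^1)$. We claim that
\begin{equation}\label{cheb}
f_n(q)=(n+1)\int_0^q\chi^n\quad(0\le q\le q_\beta),\qquad\bar f_n=(n+1)\int_0^1\chi^n.
\end{equation}
This is clear for $n=0$. For the induction step, multiply $N^{-1}(\sigma^1)^\top JT_n(J)\sigma^2$ by a continuous function of $R_{12}$ and integrate the first factor $J$ by parts. The derivative of $T_n(J)$ contributes the same expression with $JT_n(J)$ replaced by $T_{n-1}(J)$, up to $o(1)$. This is because $(T_n(x)-T_n(y))/(x-y)$ integrates in $y$ against the semicircle law to $T_{n-1}(x)$. The derivatives of the Gibbs weights give, by concentration and (B),
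\[
f_{n+1}(q)=\beta\Bigl(f_n(q)+q\bar f_n-2\,\e\bigl[U_{13}f_n(U_{23})\,\big|\,U_{12}=q\bigr]\Bigr)
\]
for $\mu$-almost every $q$. In the same way $\bar f_{n+1}=\beta\bigl(\bar f_n-\int tf_n(t)\,d\mu(t)\bigr)$. For $0<q<q_\beta$, the law of three replicas of a Ruelle cascade \cite{Pan13} gives
\[
2\,\e\bigl[U_{13}f(U_{23})\,\big|\,U_{12}=q\bigr]=\int_{[0,q)}tf(t)\,d\mu+\zeta(q)qf(q)+\int_{(q,1]}\bigl(qf(t)+tf(q)\bigr)\,d\mu.
\]
Extend $f_n$ from $[0,q_\beta]$ to $[0,1]$ by the formula in (\ref{cheb}), so that $f_n(1)=\bar f_n$. By continuity the recursion holds on all of $(0,q_\beta)$, and differentiating it gives
\[
f_{n+1}'(q)=\chi(q)f_n'(q)+\beta\int_q^1\zeta f_n'=(n+2)\chi(q)^{n+1}.
\]
Similarly, $\bar f_{n+1}=\beta\int_0^1\zeta\,(tf_n)'\,dt=\int_0^1\bigl(\chi f_n'+\beta\int_t^1\zeta f_n'\bigr)dt=(n+2)\int_0^1\chi^{n+1}$. This proves (\ref{cheb}), and the limits do not depend on the subsequence.

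Now take $\varphi=T_n^2=\sum_{j=0}^nT_{2j}\ge0$, with limits $k(q)$ and $\bar k$. Since $\chi(t)\ge1-\beta t$, we have $\bar k\ge(n+1)/\beta$. For $\varepsilon\le q\le q_\beta$, the difference $\bar k-k(q)$ is at most $\sum_{j\ge0}(2j+1)\chi(\varepsilon)^{2j}$, which is bounded uniformly on $I$. So we can fix $n$, independent of $\beta$, such that $k(q)\ge0.9\bar k$ on $[\varepsilon,q_\beta]$. By (\ref{holder}) there are $x,h>0$, independent of $\beta$, such that for large $N$,
\[
|k_N(q)|\ge0.85\bar k\ \mbox{ if }\ \varepsilon\le|q|\le q_\beta+x,\qquad|k_N(q)|\le0.05\bar k\ \mbox{ if }\ |q|\le h.
\]
Let $e_l$ be the unit vector in the direction of $\varphi(J)^{1/2}\sigma^l$. On the event in the lemma, apart from (\ref{top}) and the exceptional events above, $|e_1\cdot e_2|\ge0.8$, $|e_2\cdot e_3|\ge0.8$ and $|e_1\cdot e_3|\le0.1$. This is impossible, since the first two inequalities force $|e_1\cdot e_3|\ge2(0.8)^2-1=0.28$.
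\eop

Small violations are handled by (\ref{GT}).

\begin{lemma}\label{LemLocal}
Let $0<a_-<a_+\le t_*/2$. There are $\eta_0,c>0$ such that, for $\beta\in I$, $a\in[a_-,a_+]$, $0\le r\le\eta_0$ and $|\eta|\le\eta_0$, the constraint
\[
Q^*_{12}=a,\qquad Q^*_{13}=r+\eta,\qquad Q^*_{23}=r-\eta
\]
admits a bound $\GG\le3\PP(\beta)-c\eta^2$.
\end{lemma}
\pf We will choose a small $t_0$ and then $\eta_0\le t_0$. The constants below depend on neither. Put $\omega=\eta/t_0$ and $v=\omega^2t_0$. Use the following increments:
\begin{enumerate}
\item[(i)] direction $(1,1,1)$ for $s\in[0,r]$, with parameter $\zeta(s)/3$;
\item[(ii)] direction $(1,1,0)$ for $s\in[r,a+v]$, with parameter $\zeta(s)/2$;
\item[(iii)] direction $(\omega,-\omega,1)$ for $t\in[r,r+t_0]$ and direction $(0,0,1)$ for $t\in[r+t_0,1]$, with parameter $\zeta(t)$;
\item[(iv)] directions $(1,0,0)$ and $(0,1,0)$ for $t\in[a+2v,1]$, with parameter $\zeta(t)$.
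\end{enumerate}
This path ends at $Q^*$. We call the first part of (iii) the \emph{mixed} increments. By Lemma \ref{LemScalar}(c), they have $m\le Ct_0$ and they are completed while $s\le Ct_0$ in (ii). We use the coordinates $x_1=x_++x_-$ and $x_2=x_+-x_-$.

\smallskip
\noindent\textit{Step 1: the first two replicas.} Delete the third coordinate, and replace $\zeta/3$ by $\zeta/2$ in (i). Let $\Pi$ be the resulting solution, which is even in $x_-$, and let $\GG_2(v)$ be the resulting bound. We claim that
\begin{equation}\label{pair}
\GG_2(v)=2\PP(\beta)+O(v^{3/2}).
\end{equation}
For $v=0$ and $s\le a$ we have $\Pi=2\Phi(s,x_+)$ on $\{x_-=0\}$. The optimal diffusion is $(X_s,0)$, and $\GG_2(0)=2\PP(\beta)$. Differentiating the equation twice in $x_-$ shows that $\Pi_{--}$ is a martingale along this diffusion, so
\begin{equation}\label{anti}
\Pi_{--}(s,X_s,0)=2\,\e\bigl[\Phi_{xx}(a,X_a)\,\big|\,X_s\bigr].
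\end{equation}
For $v>0$ there are three changes, and we compute their effect on $\Pi(0,0)$ from (\ref{comp}). The errors are $O(v^{3/2})$, because the spatial derivatives are bounded, $\zeta$ is Lipschitz on $[0,t_*]$, and the optimal diffusion moves by $O(\sqrt v)$ in $L^2$. With all functions evaluated at $(a,X_a)$:
\begin{itemize}
\item the variance $v$ in the coordinate $x_-$ adds $v\,\e\Phi_{xx}$, by (\ref{anti}) and since $\Pi_-$ vanishes at $x_-=0$;
\item lengthening (ii) by $v$ adds $v\,\e(\Phi_{xx}+\zeta\Phi_x^2)$;
\item shortening (iv) by $2v$ adds $-2v\,\e(\Phi_{xx}+\zeta\Phi_x^2)$.
\end{itemize}
The total is $-v\zeta(a)\e\Phi_x^2=-v\beta^2\zeta(a)a$, since $\Gamma(a)=a$. The last term of (\ref{GT}) is
\[
-\beta^2\int_0^{a+v}s\zeta(s)\,ds-\beta^2\int_{a+2v}^1t\zeta(t)\,dt+O(v^2),
\]
which changes by $v\beta^2\zeta(a)a+O(v^2)$. The first order terms cancel, and (\ref{pair}) follows.

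\smallskip
\noindent\textit{Step 2: adding the third replica.} Apply (\ref{comp}) with $\widetilde\Psi=\Pi+\Phi(\cdot,x_3)$, each term at its own clock. During (i),
\[
\mathcal L\widetilde\Psi=\frac\zeta2\Bigl(\frac{(\Pi_++\Phi_x)^2}3-\frac{\Pi_+^2}2-\Phi_x^2\Bigr)\le0.
\]
The mixed increments contribute $\omega m\Pi_-\Phi_x$ per unit of $t$, and the other increments contribute nothing. During the mixed increments, $Z^-$ equals $\omega$ times the change of $Z^3$ since $t=r$. Also $|\Pi_-|\le C|x_-|$ and $|\Phi_x|\le C|x_3|$. So $\e|\Pi_-\Phi_x|\le C|\omega|t_0$, and the total contribution is at most $C\omega^2t_0^3=Ct_0\eta^2$.

The integral in (\ref{GT}) equals the sum of those for the pair and for one replica, plus a nonnegative contribution of the entries $Q_{13},Q_{23}$ during the mixed increments. With (\ref{pair}), this gives
\begin{equation}\label{zero}
\GG|_{\lambda=0}\le3\PP(\beta)+Ct_0\eta^2+Ct_0^{-3/2}|\eta|^3.
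\end{equation}

\smallskip
\noindent\textit{Step 3: the multiplier.} Take $\phi(\epsilon)=\epsilon_3(\epsilon_1-\epsilon_2)$. After the mixed increments, $\Psi=\widetilde\Psi$ and the pair evolves independently of the third coordinate. Evaluating at the end of these increments,
\[
\partial_\lambda\GG|_{\lambda=0}=\beta^{-1}\e\bigl[u(r+t_0,Z^3)\,\Pi_-(Z^+,Z^-)\bigr]-2\eta.
\]
At this time $Z^+$, $Z^3$ and $Z^-/\omega$ are of order $\sqrt{t_0}$ in every $L^p$, and $\e Z^3Z^-=\omega t_0(1+O(\sqrt{t_0}))$. Since $u_x(0,0)=1$, we have $u(r+t_0,x)=x(1+O(t_0+x^2))$. By (\ref{anti}) and Lemma \ref{LemScalar}(a),
\[
\Pi_-=2\beta x_-\bigl(\chi(a)+O(\sqrt{t_0}+|x_+|+|x_-|)\bigr).
\]
Hence $\partial_\lambda\GG|_{\lambda=0}=-2\eta\,(1-\chi(a)+O(\sqrt{t_0}))$. The quantity $1-\chi(a)$ is bounded below for $a\ge a_-$. The lemma follows from (\ref{lambda}) and (\ref{zero}), choosing first $t_0$ and then $\eta_0$ small.
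\eop

\noindent\textbf{Proof of Proposition \ref{PropUltra}.} Let $r_0=\min\bigl(\eta_0,h(\min(a_-,\eta_0))\bigr)$. By Lemma \ref{LemHub}, up to probability $2e^{-cN}$ we may assume that $|R_{13}|,|R_{23}|\le\eta_0$. Flipping replicas, we may assume that $R_{12}>0$ and $R_{13}+R_{23}\ge0$. Then $|R_{13}-R_{23}|>\eta$, and we apply Lemmas \ref{LemLocal} and \ref{LemProb} to each of the at most $(N+1)^3$ overlap matrices.
\eop

\section{Proof of the main results.}

\noindent\textbf{Proof of Theorem \ref{ThNo}.} We have $F_N'(\beta)=\frac\beta2(1-\e\langle R_{12}^2\rangle_\beta)$ and $\PP'(\beta)=\frac\beta2(1-\int q^2d\mu_\beta)$ \cite{Pan13}. The $F_N$ are convex and $\PP'$ is continuous, so $F_N'\to\PP'$ uniformly on $I$. Therefore $\e\langle R_{12}^2\rangle_\beta\ge c$ on $I$, and $\p_\beta(|R_{12}|\ge\varepsilon_0)\ge c/2$ for a small $\varepsilon_0$. Now use Lemma \ref{LemConc}(b).
\eop

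We turn to the construction of the observable for Theorem \ref{ThMain}. Fix $\varepsilon,\kappa>0$ and set
\[
p=\min(\kappa/4,1/20),\qquad\delta=N^{-p},\qquad\eta=\delta^{1/8},\qquad k=\lceil10/p\rceil.
\]
We choose $k+1$ overlap levels, independent of $N$, starting from the largest. Let $a_+=\min(\varepsilon,t_*/2)$ and
\[
r_{k+1}=\tfrac12\min\bigl(a_+,h(a_+)\bigr),\quad a_-=\min\bigl(r_{k+1}/2,\,h(r_{k+1}/2)\bigr),\quad A_{k+1}=[a_-,a_+].
\]
For $j=k,\ldots,1$, choose $r_j>0$ so that $2r_j$ is smaller than $t_*/2$ and than the threshold $r_0$ of Proposition \ref{PropUltra} for the interval $A_{j+1}$. Put $A_j=[r_j/2,3r_j/2]$. Let $\beta_0$ be given by Proposition \ref{PropTemp} for the interval $A_1$, and put $\beta_1=\beta_0+\delta$ and $G=G_{\beta_0}$. Define the bands
\[
\NN_j(\sigma,w)=\bigl\{\tau\in\Sigma_N:\bigl||R(\sigma,\tau)|-r_j\bigr|\le wr_j\bigr\}
\]
and the three scales
\[
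K_0=c_0N\delta^2\ \ll\ K_1=N\delta^{3/4}\ \ll\ K_2=N\delta^{2/3}.
\]
By Proposition \ref{PropTemp} and Lemma \ref{LemProb}, we can fix $c_0>0$ so that $(G\times G_{\beta_1})(|R_{12}|\in A_1)\le e^{-2K_0}$ with probability tending to one. By Markov's inequality,
\begin{equation}\label{far}
\p_{\beta_1}\bigl(G(\NN_1(\sigma,1/2))\le e^{-K_0}\bigr)\to1.
\end{equation}

Given $g$ and $1\le j\le k$, call a pair $(\sigma,\rho)$ \emph{$j$-good} if
\[
G\Bigl(\tau:\min\bigl(|R(\tau,\sigma)|,|R(\tau,\rho)|\bigr)\le2r_j,\ \bigl||R(\tau,\sigma)|-|R(\tau,\rho)|\bigr|>\eta r_j\Bigr)\le e^{-K_2}.
\]
For such a pair and $w\le1/2$, the band $\NN_j(\sigma,w)$ is contained in $\NN_j(\rho,w+\eta)$ up to a set of $G$-mass at most $e^{-K_2}$, and the same holds with $\sigma$ and $\rho$ exchanged. Call $\sigma$ \emph{regular} if
\begin{align}
&G\bigl(\NN_j(\sigma,1/16)\bigr)\ge e^{-K_1/2}&&\mbox{for }j\le k+1,\label{reg1}\\
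&G\bigl(\tau:|R(\sigma,\tau)|\in A_{j+1},\ (\sigma,\tau)\mbox{ is not $j$-good}\bigr)\le e^{-K_2}&&\mbox{for }j\le k.\label{reg2}
\end{align}

\begin{lemma}\label{LemReg}
Uniformly over $\beta,\beta'\in[\beta_0,\beta_1]$, the following holds for $(\sigma,\rho)$ with $\p_{\beta,\beta'}$-probability at least $1-\exp(-cN\delta^{3/2})$. Both $\sigma$ and $\rho$ are regular and, if $|R(\sigma,\rho)|\ge\varepsilon$, there is $\tau$ such that $(\sigma,\tau)$ and $(\rho,\tau)$ are $k$-good.
\end{lemma}
\pf Since $\delta^2\ll\delta^{3/2}$, Lemma \ref{LemConc}(b) reduces the claim to $\beta=\beta'=\beta_0$. The function $f=\log G(\NN_j(\sigma,1/16))$ is invariant and $C\sqrt N$-Lipschitz. By (A) and (B), $\e\,e^f\ge c$, so $f\ge-C$ with probability bounded away from zero. By Lemma \ref{LemConc}(a),
\begin{equation}\label{near}
\p_{\beta_0}(f<-y)\le\exp(-cy^2/N)\quad\mbox{for }y\ge N^{2/3}.
\end{equation}
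Taking $y=K_1/2$ gives (\ref{reg1}). By Proposition \ref{PropUltra} and two applications of Markov's inequality, (\ref{reg2}) fails with probability at most $k\exp(2K_2-cN\delta^{1/2})$.

Now let $|R(\sigma,\rho)|\ge\varepsilon$ and $\tau\in\NN_{k+1}(\sigma,1/2)$, so that $|R(\sigma,\tau)|\in A_{k+1}$. If $|R(\rho,\tau)|>a_+$, then $(\sigma,\rho,\tau)$ is in the event of Lemma \ref{LemHub} with threshold $a_+$. If $|R(\rho,\tau)|<a_-$, then $(\rho,\sigma,\tau)$ is in that event with threshold $r_{k+1}/2$. So, except with probability $2e^{K_2-cN}$, the set of $\tau$ in this band with $|R(\rho,\tau)|\notin A_{k+1}$ has $G$-mass at most $e^{-K_2}$. The band has mass at least $e^{-K_1/2}>3e^{-K_2}$. By (\ref{reg2}) for $\sigma$ and for $\rho$, it contains the required $\tau$.
\eop

We now define invariant functions $B_1,\ldots,B_k$ of $(g,\sigma)$ with values in $[0,1]$. Let
\[
B_1(\sigma)=8\int_{1/8}^{1/4}\min\Bigl(1,-\frac{\log G(\NN_1(\sigma,w))}{K_0}\Bigr)\,dw.
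\]
For $j\ge2$ we average an extreme upper quantile of $B_{j-1}$ over the band of level $j$. With $\sup\emptyset=0$, put
\begin{align*}
y_j(\sigma;w,v)&=\sup\bigl\{y\in[0,1]:G\bigl(\tau\in\NN_j(\sigma,w):B_{j-1}(\tau)\ge y\bigr)\ge e^{-v}\bigr\},\\
B_j(\sigma)&=\frac8{K_1}\int_{1/8}^{1/4}\int_{K_1}^{2K_1}y_j(\sigma;w,v)\,dv\,dw.
\end{align*}
The function $y_j$ is nondecreasing in $w$ and in $v$. The average over $v$ makes $B_j$ Lipschitz in the disorder, and the average over $w$ absorbs the error in ultrametricity.

\begin{lemma}\label{LemLip}
$B_k$ is $L$-Lipschitz in $g$, with $L=CN^{-1/2}\delta^{-2}$.
\end{lemma}
\pf If $|g-g'|=d$, the two measures $G$ differ by a factor of at most $e^{C\sqrt Nd}$. So $B_1$ has Lipschitz constant $L_1\le C\sqrt N/K_0$. If $B_{j-1}$ is $L_{j-1}$-Lipschitz, then
\[
y_j(g,\sigma;w,v)\le y_j(g',\sigma;w,v+C\sqrt Nd)+L_{j-1}d.
\]
Since $0\le y_j\le1$, averaging over $v$ gives $L_j\le L_{j-1}+C\sqrt N/K_1$.
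\eop

\begin{lemma}\label{LemSmooth}
Let $\sigma$ be regular and put $\varepsilon_j=(40\eta)^j$. If $(\sigma,\rho)$ is $j$-good, then $|B_j(\sigma)-B_j(\rho)|\le\varepsilon_j$. Moreover, $|B_j(\sigma)-B_{j-1}(\sigma)|\le\varepsilon_{j-1}$ for $2\le j\le k$.
\end{lemma}
\pf Let $\ell_\sigma(w)$ be the integrand in $B_1(\sigma)$, and let $(\sigma,\rho)$ be $1$-good. If $\ell_\sigma(w)<1$, then $G(\NN_1(\sigma,w))>e^{-K_0}\ge2e^{-K_2}$, so $G(\NN_1(\rho,w+\eta))$ is at least half as large. In all cases $\ell_\rho(w+\eta)\le\ell_\sigma(w)+1/K_0$. Averaging over $w$ and using symmetry, $|B_1(\sigma)-B_1(\rho)|\le8\eta+1/K_0\le\varepsilon_1$.

Let $j\ge2$. By (\ref{reg2}) and the induction hypothesis for the same $\sigma$, we have $|B_{j-1}(\tau)-B_{j-1}(\sigma)|\le\varepsilon_{j-1}$ for all $\tau\in\NN_j(\sigma,1/2)$ outside a set of mass at most $e^{-K_2}$. Together with (\ref{reg1}), this gives
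\begin{equation}\label{osc}
|y_j(\sigma;w,v)-B_{j-1}(\sigma)|\le\varepsilon_{j-1}\quad\mbox{for }\tfrac1{16}\le w\le\tfrac12,\ K_1-1\le v\le2K_1+1.
\end{equation}
This proves the second claim. Now let $(\sigma,\rho)$ be $j$-good. For $v$ in this range, $e^{-v}-e^{-K_2}\ge e^{-v-1}$. So, on the rectangle of integration,
\[
y_j(\sigma;w-\eta,v-1)\le y_j(\rho;w,v)\le y_j(\sigma;w+\eta,v+1).
\]
Both $B_j(\sigma)$ and $B_j(\rho)$ therefore lie between the averages of $y_j(\sigma;\cdot,\cdot)$ over two translates of this rectangle. These translates share all but a fraction $16\eta+2/K_1$ of their area. By (\ref{osc}), the two averages differ by at most $2\varepsilon_{j-1}(16\eta+2/K_1)\le\varepsilon_j$.
\eop

\noindent\textbf{Proof of Theorem \ref{ThMain}.} Let $B=B_k$ and $\bar B(\beta)=\e\langle B\rangle_\beta$, which is a continuous function of $\beta$. By (\ref{near}) with $y=N^{2/3}\ll K_0$, we have $B_1\to0$ in $\p_{\beta_0}$-probability. By (\ref{far}), $B_1=1$ with $\p_{\beta_1}$-probability tending to one. By Lemmas \ref{LemReg} and \ref{LemSmooth}, $|B-B_1|\le C\eta$ with probability tending to one under both laws. Hence
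\[
\bar B(\beta_0)\to0,\qquad\bar B(\beta_1)\to1.
\]
By the intermediate value theorem, there are points $\beta^1,\ldots,\beta^M\in[\beta_0,\beta_1]$ at which the values of $\bar B$ are at least $3LN^p$ apart, with
\[
M\ge\frac c{LN^p}\ge cN^{1/2-3p}\ge N^{1/2-\kappa}.
\]
Let $i\ne j$, and let $(\sigma,\rho)$ have the law $\p_{\beta^i,\beta^j}$. The function $B$ is invariant, so Lemmas \ref{LemConc}(a) and \ref{LemLip} show that
\begin{equation}\label{apart}
|B(\sigma)-B(\rho)|\ge LN^p
\end{equation}
except with probability $4\exp(-N^{2p}/2)$. On the other hand, Lemmas \ref{LemReg} and \ref{LemSmooth} show that, except with probability $\exp(-cN\delta^{3/2})$, the inequality $|R(\sigma,\rho)|\ge\varepsilon$ implies
\[
|B(\sigma)-B(\rho)|\le|B(\sigma)-B(\tau)|+|B(\rho)-B(\tau)|\le2(40\eta)^k\le\frac2N.
\]
This contradicts (\ref{apart}). So $|R(\sigma,\rho)|\ge\varepsilon$ can occur only on the union of the two exceptional events, whose probability is at most $\exp(-N^p)$.
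\eop

\end{document}
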